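\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
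\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{COR}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Frobenius liftable singularities and cusps]
{Frobenius liftable singularities and cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the Frobenius liftable $\Q$-Gorenstein isolated singularities
that are not strongly $F$-regular, in every dimension at least three and
every positive characteristic. They are the wild quotients of formal tori
and the cusps, which are rings of Fourier--Jacobi series over ordinary
abelian varieties. This is a local counterpart of the theorem of Mehta and
Srinivas. Resolution of singularities is not assumed: a log resolution of
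a finite cover is constructed from the lifting of Frobenius. As an
application, we extend the Mehta--Srinivas theorem to projective varieties
with isolated singularities. Both results fail for non-isolated
singularities in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$.
By an \emph{isolated singularity} we mean a normal complete local
$k$-algebra $(R,\m)$ with residue field $k$ such that
$U=\Spec R\setminus\{\m\}$ is regular. It is \emph{$F$-liftable} if $R$
and its Frobenius endomorphism lift to a flat $W_2(k)$-algebra.

In dimension two, Kawakami and Takamatsu \cite{KT1,KT2} showed that the
$F$-liftable singularities are the $F$-pure ones, with the exception of
$E_8^1$ in characteristic five. In higher dimensions the condition is far
more rigid. Following Zdanowicz \cite{Zda}, they proved that the
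three-dimensional ordinary double point is the only singular $F$-liftable
isolated complete intersection of dimension at least three \cite{KT3}.

Beyond complete intersections, the problem has two halves. The strongly
$F$-regular half contains the toric singularities. The other half contains
the cones over ordinary abelian varieties and the surface cusps. Its
global counterpart is a theorem of Mehta and Srinivas \cite{MS}: a smooth
projective $F$-liftable variety with numerically trivial canonical class
is an \'etale quotient of an ordinary abelian variety. Our main result
settles this second half for $\Q$-Gorenstein isolated singularities.

\begin{theo}\label{thm:main}
Let $R$ be a $\Q$-Gorenstein isolated singularity of dimension $d\ge3$
that is not strongly $F$-regular. Then the following are equivalent:
\begin{enumerate}[(1)]
\item $R$ is $F$-liftable.
\item $R$ is $F$-pure and $F^{e*}\Omega^1_U\cong\Omega^1_U$ for some
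$e\ge1$.
\item One of the following holds.
\begin{enumerate}[(a)]
\item $R\cong k[[\Z_p^d]]^G$, where $G\subset\GL_d(\Z_p)$ is a finite
group of order divisible by $p$ in which no nontrivial element has the
eigenvalue $1$.
\item $R$ is a cusp in the sense of Definition~\ref{def:cusp}.
\end{enumerate}
\end{enumerate}
\end{theo}

Here $k[[\Z_p^d]]$ is the completed group algebra, that is, the coordinate
ring of the formal torus $\widehat{\mathbb G}_m^d$. Case (a) includes the
terminal non-Cohen--Macaulay singularity $\mathbb G_m^3/\{\pm1\}$ in
characteristic two found by Totaro \cite{Tot}. A cusp has the form
\begin{equation}\label{eq:fourier}
 R\cong\Bigl(\prod_{m\in M\cap\sC^\vee}H^0(A,L_m)\Bigr)^\Gamma,
\end{equation}
where $P=\Spec_A\bigoplus_{m\in M}L_m$ is a torus torsor over an ordinary
abelian variety $A$, and $\Gamma\subset\Aut(P)$ acts cocompactly on the
projectivization of an open convex cone $\sC$. If the torus has rank one,
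we obtain cones over $A$ and their quotients. If $A$ is a point, we obtain
the \emph{toric cusps}, whose complex versions were introduced by
Tsuchihashi \cite{Tsu} and include the Hilbert modular cusps. Over
$\mathbb C$, both types occur as singularities with non-invertible
endomorphisms \cite{BdFF}.

Condition (2) makes no reference to liftings. It holds when $R$ is
$F$-pure with free module of derivations. Thus all $F$-pure isolated
counterexamples to the Lipman--Zariski conjecture of dimension at least
three that are not strongly $F$-regular appear in (3); see \cite{Gra} for
surfaces. Case (a) requires that $p-1$ divide $d$, which leads to the
following dichotomy.

\begin{COR}\label{cor:main}
Let $R$ be an $F$-liftable $\Q$-Gorenstein isolated singularity of
dimension $d\ge3$, and suppose that $p-1\nmid d$.
\begin{enumerate}[(1)]
\item If $R$ is klt, then it is strongly $F$-regular. Otherwise it is a
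cusp.
\item If $d=3$ and $R$ is not klt, then some finite cover of $R$, \'etale
over $U$, is a toric cusp or a completed cone over an ordinary abelian
surface.
\end{enumerate}
\end{COR}

Our second result extends the theorem of Mehta and Srinivas to singular
varieties.

\begin{theo}\label{thm:global}
Let $X$ be a normal projective $F$-liftable variety of dimension $d\ge3$
with isolated singularities. Suppose that $K_X\cdot H^{d-1}\ge0$ for an
ample divisor $H$. Then $X$ is the quotient of an ordinary abelian variety
by a finite group acting freely outside a finite set.
\end{theo}

Isolatedness cannot be dropped from either theorem, in any characteristic,
and Theorem~\ref{thm:global} is false for $d=2$
(Remark~\ref{rem:sharp}). We do not treat the strongly $F$-regular half of
the problem. Through the cone construction, it contains the classification
of $F$-liftable Fano manifolds predicted in \cite[Conjecture~1]{AWZ}.

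The main difficulty in Theorem~\ref{thm:main} is that neither resolution
of singularities nor the minimal model program is available. We first use
the finite length of $H^1(U,T_U)$ to turn a Frobenius lifting into a
$\Z_p$-local system $\Lambda$ of multiplicative coordinates on $U$. This
step combines the finite-length idea of \cite{KT3} with the canonical
liftings of \cite[Appendix]{MS} and the canonical coordinates of
\cite[Chapter~III]{Moc}. The covers trivializing $\Lambda/p^n$ are graded
by $(\Z/p^n)^d$, much as Frobenius pushforwards decompose on toric and
ordinary abelian varieties \cite{Ach,ST}. We then show that $\Lambda$ has
finite monodromy along every arc. This gives a blow-up on which, after a
finite cover, $\Lambda$ is unramified. Replacing its center by the
smallest graded ideal containing it produces a toroidal model. Finally, we
apply the logarithmic Mehta--Srinivas theorem of Achinger, Witaszek and
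Zdanowicz \cite{AWZ} to the exceptional strata, and recover $\sC$ from a
Newton polyhedron.

\subsection*{Notation and conventions}
Unless stated otherwise, $R$ is an isolated singularity of dimension
$d\ge3$, with punctured spectrum $U$ and fraction field $K$. It is
$F$-finite and excellent, and $\Omega^1_U$ is locally free of rank $d$
\cite[Section~2]{KT3}. We write $T_U$ for its dual, and
$B\Omega^1\subset Z\Omega^1\subset F_*\Omega^1$ for the exact and the
closed forms. A \emph{log resolution} of $R$ is a blow-up $Y\to\Spec R$
of an $\m$-primary ideal such that $Y$ is regular and the reduced
exceptional divisor $E$ has simple normal crossings. The completion of $Y$
along $E$ is denoted by $\widehat Y$.

\section{Frobenius splittings and cusps}

\subsection{Sections of the Cartier operator}
Let $\xi\colon\Omega^1_U\to Z\Omega^1_U$ be an $\sO_U$-linear section of
the Cartier operator in the exact sequence
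\begin{equation}\label{eq:cartier}
 0\longrightarrow B\Omega^1_U\longrightarrow Z\Omega^1_U
 \xrightarrow{\ C\ }\Omega^1_U\longrightarrow0.
\end{equation}
The rule $\sigma(f)\eta=C(f\cdot(\wedge^d\xi)(\eta))$, for
$\eta\in\omega_U$, defines a Frobenius splitting $\sigma$ of $U$, and
hence of $R$. Viewed as a section of $\omega_U^{1-p}$, it is the
determinant of the linearization $F^*\Omega^1_U\to\Omega^1_U$ of $\xi$. We
call $\xi$ \emph{ordinary} if this linearization is an isomorphism.

\begin{lem}[{cf.\ \cite[Section~3.3]{KT1}}]\label{lem:criterion}
The ring $R$ is $F$-liftable if and only if \eqref{eq:cartier} splits.
\end{lem}

\begin{proof}
A lifting $\widetilde F$ gives the section $d\widetilde F/p$ \cite{BTLM}.
Conversely, given $\xi$, set
\[
 \widetilde R=\{(a,b)\in W_2(R)\mid \xi(da)=a^{p-1}da+db\}.
\]
Both sides of the equation are derivations of $W_2(R)$, so $\widetilde R$
is a $W_2(k)$-subalgebra. It is stable under the Witt Frobenius. Since $U$
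is $F$-split, we have $H^0(U,B\Omega^1_U)=dR$, and so $\widetilde R\to R$
is surjective. Its kernel is $\{(0,c^p)\mid c\in R\}$. As
$p(a,b)=(0,a^p)$, this kernel is both the image and the kernel of
multiplication by $p$. Thus $\widetilde R$ is a flat lifting of $R$.
\end{proof}

\begin{lem}\label{lem:ordinary}
If $R$ is $\Q$-Gorenstein and not strongly $F$-regular, then every section
$\xi$ is ordinary.
\end{lem}

\begin{proof}
Let $D\sim(1-p)K_R$ be the divisor of $\sigma$, and suppose that $D\ne0$.
A multiple of $D$ is the divisor of a nonzero element $c\in\m$. The
divisor of $\sigma^e$ is $(1+p+\dots+p^{e-1})D$. For large $e$ we can
therefore write $\sigma^e=\varphi(c\,\cdot)$ with
$\varphi\colon F^e_*R\to R$, and then $\varphi(c)=1$. Since $R_c$ is
regular, $R$ is strongly $F$-regular by \cite[Theorem~3.3]{HH}, a
contradiction.
\end{proof}

\begin{lem}\label{lem:vanishing}
If $R$ is $F$-pure and $F^{e*}\Omega^1_U\cong\Omega^1_U$ for some
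$e\ge1$, then $H^1(U,T_U\otimes B\Omega^1_U)=0$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be a vector bundle on $U$. Since $d\ge3$, the space
$H^1(U,\mathcal V)$ is finite-dimensional by Grothendieck's finiteness
theorem. A Frobenius splitting gives
\[
 H^1(U,F^*\mathcal V)\cong H^1(U,\mathcal V)\oplus
 H^1(U,\mathcal V\otimes B\Omega^1_U).
\]
Hence the periodic sequence $h^1(U,F^{i*}T_U)$ is nondecreasing, and so it
is constant.
\end{proof}

\subsection{Cusps}
Let $\T$ be a torus with character lattice $M$ and dual lattice $N$, and
let $P=\Spec_A\bigoplus_{m\in M}L_m$ be a $\T$-torsor over an abelian
variety $A$, which may be a point. Every map from $\T$ to an abelian
variety is constant, and every automorphism of the variety $\T$ is a
translate of a group automorphism. The torsor structure is therefore
intrinsic to the variety $P$. In particular, $\Aut(P)$ acts on $A$ and on
$N$. For a fan $\Sigma$ in $N_\R$, we call
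$P_\Sigma=P\times^{\T}X(\Sigma)$ a \emph{toric bundle} over $A$. We write
$\widehat P_\Sigma$ for its completion along the boundary
$P_\Sigma\setminus P$.

\begin{defn}\label{def:cusp}
We say that $R$ is a \emph{cusp} if there exist
\begin{enumerate}[(i)]
\item a torsor $P$ under a torus of positive rank over an ordinary abelian
variety;
\item a nonempty open convex cone $\sC\subset N_\R$ whose closure contains
no line, and a regular fan $\Sigma$ with support $\sC\cup\{0\}$ that is
locally finite on $\sC$;
\item a subgroup $\Gamma\subset\Aut(P)$ preserving $\Sigma$, and a normal
subgroup $\Gamma'$ of finite index acting freely on the nonzero cones;
\item a normal finite extension $R\subset R'$, \'etale over $U$ and Galois
with group $\Gamma/\Gamma'$, and an equivariant log resolution $Y$ of $R'$,
\end{enumerate}
together with a $\Gamma$-equivariant map $\widehat P_\Sigma\to\widehat Y$
that is a $\Gamma'$-torsor for the Zariski topology.
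\end{defn}

In this situation $\Gamma$ has finitely many orbits on $\Sigma$. Every ray
of $\Sigma$ lies in the open cone $\sC$, so the functions on
$\widehat P_\Sigma$ are the series $\sum_{m\in M\cap\sC^\vee}f_m$ with
$f_m\in H^0(A,L_m)$. The theorem on formal functions now gives
\eqref{eq:fourier}.

\begin{prop}\label{prop:converse}
The rings in Theorem~\ref{thm:main}(3) are $F$-liftable.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:criterion}, it suffices to find an equivariant section
of $C$ on a Galois \'etale cover of $U$.

In case (a), put $\Lambda=\Z_p^d$. The fixed scheme of $\gamma\in G$ is
$\Spec k[[\Lambda/(\gamma-1)\Lambda]]$. Thus the eigenvalue condition says
exactly that $G$ acts freely on the punctured spectrum. The section fixing
the forms $\dlog[\lambda]$, $\lambda\in\Lambda$, is equivariant.

In case (b), the sheaf of logarithmic one-forms on $P_\Sigma$ is the
pullback of the bundle $\mathcal E$ on $A$ of $\T$-invariant one-forms.
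This bundle is an extension of $M\otimes\sO_A$ by $\Omega^1_A$. The closed
invariant forms $\mathcal Z$ fit into an exact sequence
\[
 0\longrightarrow B\Omega^1_A\longrightarrow\mathcal Z
 \xrightarrow{\ C\ }\mathcal E\longrightarrow0.
\]
Since $A$ is ordinary, $B\Omega^1_A$ has no cohomology, and so
$\Ext^i(\mathcal E,B\Omega^1_A)=0$ for all $i$. The sequence therefore has
a unique section. It extends $p$-linearly to a section of the logarithmic
Cartier operator on $P_\Sigma$, which is $\Gamma$-equivariant by
uniqueness. This section descends to $\widehat Y$, algebraizes to $Y$ by
formal GAGA, and restricts to the required section on $Y\setminus E$.
\end{proof}

We will use the following result, which is due to \cite{MS} when $D=0$.

\begin{thm}[{\cite[Theorem~5.1.1]{AWZ}}]\label{thm:awz}
Let $W$ be a smooth projective $F$-split variety and $D$ a normal
crossings divisor such that $\Omega^1_W(\log D)$ is trivial. Then a finite
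\'etale cover of $W$ is a toric bundle over an ordinary abelian variety,
with boundary the preimage of $D$.
\end{thm}

The torus in \cite{AWZ} need not be split, but it splits on a further
cover. Since complete toric varieties are simply connected, we may also
take the cover to be Galois.

\section{Multiplicative coordinates}

Let $\nu_n=\sO^\times/(\sO^\times)^{p^n}$, a sheaf on the \'etale site of
$U$. Raising to the power $p^n$ gives an exact sequence
$0\to\nu_1\to\nu_{n+1}\to\nu_n\to0$. The map $\dlog$ identifies $\nu_1$
with the sheaf of closed one-forms fixed by $C$.

\begin{prop}\label{prop:lambda}
Suppose that \eqref{eq:cartier} has an ordinary section $\xi$. Then there
is a lisse $\Z_p$-sheaf $\Lambda$ on $U$, free of rank $d$, with
compatible embeddings $\Lambda_n:=\Lambda/p^n\subset\nu_n$ such that
$\dlog\colon\Lambda_1\otimes\sO_U\to\Omega^1_U$ is an isomorphism.
\end{prop}

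\begin{proof}
Regard $\xi$ as a $p$-linear endomorphism of $\Omega^1_U$. Its
linearization is invertible. Hence $1-\xi$ is surjective for the \'etale
topology, and its kernel $\Lambda_1$ is an $\mathbb F_p$-local system with
$\Lambda_1\otimes\sO_U\cong\Omega^1_U$ \cite[Proposition~4.1.1]{Kat}.
Because $C\xi=1$, a form $\eta$ lies in $\nu_1$ if and only if
$(1-\xi)\eta$ lies in $B\Omega^1_U$. Thus $\Lambda_1\subset\nu_1$ and
\begin{equation}\label{eq:quotient}
 \nu_1/\Lambda_1\cong B\Omega^1_U.
\end{equation}

Suppose that $\Lambda_n$ has been constructed, and let
$\mathcal N\subset\nu_{n+1}$ be its preimage. Then $p^n\mathcal N$ is the
subsheaf $\Lambda_1\subset\nu_1\subset\nu_{n+1}$. We obtain an extension
of $\Z/p^n$-modules
\[
 0\longrightarrow B\Omega^1_U\longrightarrow\mathcal N/p^n\mathcal N
 \longrightarrow\Lambda_n\longrightarrow0.
\]
Its class lies in
$H^1(U,\Lambda_1^\vee\otimes B\Omega^1_U)=H^1(U,T_U\otimes B\Omega^1_U)$,
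which vanishes by Lemma~\ref{lem:vanishing}. Let
$\Lambda_{n+1}\subset\mathcal N$ be the preimage of the image of a
section. It is an extension of $\Lambda_n$ by
$\Lambda_1=p^n\Lambda_{n+1}$, and hence is locally free of rank $d$ over
$\Z/p^{n+1}$.
\end{proof}

\begin{notation}\label{not:tower}
Until the end of Section~\ref{sec:cusp}, we fix a sheaf $\Lambda$ as in
the conclusion of Proposition~\ref{prop:lambda}. We use the same letter
for its geometric generic stalk. Let $\Pi\subset\GL(\Lambda)$ be the
monodromy group, and let $\Pi_n$ be the subgroup acting trivially on
$\Lambda/p^n$. The group $\Pi_2$ is torsion-free.

Let $U_n\to U$ be the connected Galois cover with group $\Pi/\Pi_n$, let
$K_n$ be its function field, and let $R_n$ be the normalization of $R$ in
$K_n$. Then $R_n$ is an isolated singularity with punctured spectrum
$U_n$. We set $K_\infty=\bigcup K_n$ and $R_\infty=\bigcup R_n$.
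\end{notation}

Locally on $U_n$, an element $\lambda\in\Lambda/p^n$ is represented by a
unit $q^\lambda$, unique up to a $p^n$-th power. The units attached to a
basis of $\Lambda/p^n$ form a $p$-basis, since their differentials form a
basis of $\Omega^1$. Consequently, for $n'\ge n$ there is a canonical
grading
\[
 \sO_{U_{n'}}=\bigoplus_{\lambda\in\Lambda/p^n}
 \sO_{U_{n'}}^{\,p^n}\,q^\lambda .
\]
It induces gradings of $R_{n'}$, $R_\infty$ and $K_\infty$. We call the
terms of $f=\sum f_\lambda$ the \emph{components of level $n$} of $f$.
Level $n+1$ refines level $n$, and
$\gamma(f_\lambda)=(\gamma f)_{\gamma\lambda}$ for $\gamma\in\Pi$.

An additive subgroup of $K_\infty$ is \emph{graded} if it contains the
components of all levels of its elements. Localizations of graded subrings
are graded, because denominators can be taken to be $p^n$-th powers.

Choose a basis $\lambda_1,\dots,\lambda_d$ of $\Lambda$, and put
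$t_j=[\lambda_j]-1$. The maps $f\mapsto\sum f_\lambda[\lambda]$ define a
ring homomorphism
\[
 \rho\colon K_\infty\longrightarrow
 \varprojlim_nK_\infty[\Lambda/p^n]=K_\infty[[t_1,\dots,t_d]].
\]
The coefficients of $\rho(f)$ and the components of $f$ have the same
$\mathbb F_p$-span. If $df=\sum_ja_j\dlog q^{\lambda_j}$, then
\begin{equation}\label{eq:taylor}
 \rho(f)\equiv f+\sum_ja_jt_j\pmod{(t_1,\dots,t_d)^2}.
\end{equation}

\section{Ramification along arcs}

\begin{lem}\label{lem:arc}
Let $x\colon R\to k[[s]]$ be a local $k$-homomorphism with $x(\m)\ne0$,
and put $L=k((s))$. Then the image $H$ of $\Gal(L^{\mathrm{sep}}/L)$ in
$\Pi$ is finite.
\end{lem}

\begin{proof}
Let $O$ be the valuation ring of $L^{\mathrm{sep}}$, and extend $x$ to a
map $R_\infty\to O$. Let $L_n$ be the field generated over $L$ by
$x(R_n)$, and let $O_n$ be its valuation ring. Then
$H=\Gal(\bigcup L_n/L)$.

We first show that the differents of the extensions $L_n/L$ are bounded.
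Choose $f_1,\dots,f_d\in R$ forming a $p$-basis of the localization at
$\ker x$. Applying $x$ to coefficients, set
\[
 \Psi=\bigl(x(\rho(f_i))-x(f_i)\bigr)_i\in O[[t_1,\dots,t_d]]^d.
\]
By \eqref{eq:taylor}, $\Psi(0)=0$, and the linear part $\Psi_1$ of $\Psi$
has determinant $\delta\ne0$. Choose $c$ with $s^c\in\delta^2O$. The
substitution $s\mapsto s+s^cz$ extends uniquely to a homomorphism
$\alpha\colon L^{\mathrm{sep}}\to L^{\mathrm{sep}}[[z]]$ that is the
identity modulo $z$. It sends $L_n$ into $L_n[[z]]$. We can write
\[
 \bigl(\alpha(x(f_i))-x(f_i)\bigr)_i=\delta^2h,\qquad h\in zO[[z]]^d.
\]
Also, $\Psi(\delta y)=\delta\Psi_1y+\delta^2\Theta(y)$, where $\Theta$ has
coefficients in $O$ and order at least two. By the formal inverse function
theorem, the equation
\[
 y+\operatorname{adj}(\Psi_1)\Theta(y)=\operatorname{adj}(\Psi_1)h
\]
has a solution $y\in zO[[z]]^d$. Multiplying by $\delta\Psi_1$ gives
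$\Psi(\delta y)=\delta^2h$.

Substituting $t=\delta y$ in $x\circ\rho$, we obtain a homomorphism
$R_\infty\to O[[z]]$. It agrees with $\alpha\circ x$ modulo $z$ and on the
$f_i$. The $f_i$ remain a $p$-basis of the localization of $R_\infty$ at
$\ker x$. The two maps therefore agree modulo $z^{p^e}$ for all $e$, so
they are equal.

It follows that $\alpha$ sends the order $k[[s]][x(R_n)]$ of $L_n$ into
$O_n[[z]]$. Since $O_n[[z]]$ is normal, $\alpha(O_n)\subset O_n[[z]]$.
Taking the coefficient of $z$, we get $s^c\,d\varpi/ds\in O_n$ for a
uniformizer $\varpi$ of $O_n$. The different is generated by $ds/d\varpi$,
and so it divides $s^c$.

Now suppose that $H$ is infinite. We show that the differents are
unbounded (cf.\ \cite{Win}). Take an open uniform subgroup $H_0$ of the
$p$-adic Lie group $H$, and let $L^i$ be the fixed field of
$H_i=H_0^{p^i}$. For $i\ge1$ we have $H_i/H_{i+2}\cong(\Z/p^2)^e$, where
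$e=\dim H\ge1$. All these extensions are totally ramified. Let $u_i\ge1$
be the largest upper ramification break of $L^{i+1}/L^i$.

Choose a character $\chi$ of $H_i/H_{i+2}$ such that $\chi^p$ has break
$u_i$. By Artin--Schreier--Witt theory, the break $b$ of $\chi$ is at
least $pu_i$. The break of $\chi|_{H_{i+1}}$ is $\psi(b)$, where $\psi$ is
the Herbrand function of $L^{i+1}/L^i$. Since $\psi$ has slope $p^e$
beyond $u_i$, we obtain
\[
 u_{i+1}\ge\psi(b)\ge p^e(p-1)u_i\ge[L^{i+1}:L^i]\,u_i.
\]
Normalize the valuation so that $s$ has value one. The cyclic subextension
defined by $\chi^p$ shows that the different of $L^{i+1}/L^i$ has value at
least $(1-1/p)u_i/[L^i:L]$. These numbers are positive and nondecreasing.
Thus the differents of $L^i/L$ are unbounded, a contradiction.
\end{proof}

\begin{prop}\label{prop:blowup}
There is a nonzero ideal $\fa\subset R$ with the following property. If
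$X_n$ denotes the normalization in $K_n$ of the blow-up of $\fa$, then
$X_n\to X_2$ is \'etale for every $n\ge2$.
\end{prop}

\begin{proof}
The isolated singularity $R_2$ is the completion of a local ring of a
variety \cite[Theorem~3.8]{Art}. By \cite{dJ} and base change, there is a
projective alteration $V\to\Spec R_2$ with $V$ regular and integral. Let
$V^\circ$ be the preimage of $U_2$.

By \cite[Proposition~4.1]{KS}, a finite \'etale cover of $V^\circ$ extends
to one of $V$ if it extends over the normalization of every curve in $V$
meeting $V^\circ$. Such a curve is finite over $R$, so its normalization
is $\Spec k[[s]]$. The monodromy of $\Lambda$ along it is a finite
subgroup of $\Pi_2$ by Lemma~\ref{lem:arc}, and is therefore trivial.
Hence $\Lambda$ extends to a lisse sheaf on $V$.

By flattening \cite{RG}, there is a nonzero ideal $\fa\subset R$ such that
the strict transform of $V$ is finite over the blow-up of $\fa$. Its
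normalization is a finite cover of $X_2$ over which $\Lambda$ extends. The
inertia subgroups of $\Pi_2$ at the points of $\varprojlim X_n$ are
therefore finite, and hence trivial.
\end{proof}

\section{Construction of a log resolution}

\subsection{A graded blow-up}
Let $\fa$ be as in Proposition~\ref{prop:blowup}. Let $J_n\subset R_n$ be
the ideal generated by the level $n$ components of the elements of $\fa$.
These ideals are $\Pi$-stable and increasing. Their union generates the
smallest graded ideal $J\subset R_\infty$ containing $\fa$.

By \'etale descent, the sheaves $J_n\sO_{X_n}$ come from an increasing
sequence of ideal sheaves on the Noetherian scheme $X_2$. We fix any
$\ell\ge2$ beyond which this sequence is constant, and put $\fb=J_\ell$.
Then
\begin{equation}\label{eq:integral}
 J\text{ is integral over }\fb R_\infty.
\end{equation}

The ideal $\fb$ is trivial on $U_\ell$. Indeed, at a point of $U_n$ the
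ideal $J_n$ is generated by $p^n$-th powers and contains $\fa\ne0$. Thus
$J$ is trivial at every point of $\varprojlim U_n$, and we can apply
\eqref{eq:integral}.

For $\ell\le n\le\infty$, let $Y_n$ be the normalization in $K_n$ of the
blow-up of $\fb$. We allow $\fb=R_\ell$, in which case $Y_n=\Spec R_n$.

\begin{lem}\label{lem:graded}
Every local ring $\sO$ of $Y_\infty$ is graded, and $\fb\sO=J\sO$ is a
graded principal ideal.
\end{lem}

\begin{proof}
Let $w$ be a real valuation of $K_\infty$ that is nonnegative on
$R_\infty$. For $f\in R_\infty$, let $w^\sharp(f)$ be the infimum of $w$
over the components of $f$. This is the Gauss valuation of the bounded
power series $\rho(f)$, so $w^\sharp$ is a valuation. Since $J$ is graded,
\eqref{eq:integral} gives $w^\sharp(\fb)\ge w(J)=w(\fb)$.

If $f$ is integral over $\fb^jR_\infty$, it follows that
$w(f_\lambda)\ge w^\sharp(f)\ge jw(\fb)$ for all $w$ and $\lambda$. By the
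valuative criterion, the integral closure of $\fb^jR_\infty$ is graded.
The scheme $Y_\infty$ is the Proj of the direct sum of these closures, so
its local rings are graded. The last assertion follows from
\eqref{eq:integral} and normality.
\end{proof}

\begin{lem}\label{lem:etale}
The morphisms $Y_n\to Y_\ell$ are \'etale.
\end{lem}

\begin{proof}
Let $(\sO,\mathfrak n)$ be the local ring of a closed point of $Y_\infty$.
Its residue field is $k$. It suffices to show that its stabilizer
$H\subset\Pi_\ell$ is finite, as it is then trivial.

Let $\p$ be the kernel of
$\sO\xrightarrow{\rho}\sO[[t_1,\dots,t_d]]\to k[[t_1,\dots,t_d]]$. It
consists of the elements none of whose components is a unit, and it is an
$H$-stable graded prime ideal. The graded ideal $\p J\sO_\p$ does not
contain $J$, so it does not contain $\fa$. Hence $\fa\sO_\p=J\sO_\p$ is
principal, and $\sO_\p$ dominates a point of $\varprojlim X_n$. By
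Proposition~\ref{prop:blowup}, $H$ acts faithfully on $\sO/\p$.

Suppose that the level one piece $\sO_\lambda$ is not contained in $\p$.
Passing to a component of higher level, we find a unit
$u_\lambda\in\sO_\lambda$. Choose $n\ge\ell$ such that these finitely many
units lie in $K_n$. For $n'\ge n$, the Noetherian normal local ring
$\sO'=\sO\cap K_{n'}$ satisfies
\[
 \sO'=(\p\cap\sO')+\sum_\lambda(\sO')^pu_\lambda.
\]
By iteration, every $f\in\sO'$ is congruent modulo $\p$ to a polynomial in
the $u_\lambda$ with coefficients in $(\sO')^{p^e}$. For
$\gamma\in H\cap\Pi_n$, we deduce that
\[
 \gamma f-f\in\bigcap_e\bigl((\p\cap\sO')+(\mathfrak n\cap\sO')^{p^e}\bigr)
 =\p\cap\sO'.
\]
Thus $H\cap\Pi_n$ acts trivially on $\sO/\p$. It is therefore trivial, and
$H$ is finite.
\end{proof}

\subsection{The local structure}
Let $B$ be the completed local ring of $Y_\ell$ at a closed point. It is a
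normal domain of dimension $d$. By Lemma~\ref{lem:etale}, it is also a
completed local ring of every $Y_n$. It therefore inherits compatible
$\Lambda/p^n$-gradings, in which the piece of degree zero is $B^{p^n}$ and
every piece has rank one over $B^{p^n}$. We call an element
\emph{homogeneous of degree $\lambda\in\Lambda$} if it is so at every
level. Since $\bigcap_n(\Frac B)^{p^n}=k$, a nonzero homogeneous element
of $\Frac B$ is determined by its degree up to a scalar.

\begin{lem}\label{lem:local}
There are a decomposition $\Lambda=\Lambda'\oplus\Lambda''$, a finitely
generated saturated monoid $Q\subset\Lambda''$ without nonzero units, and
an isomorphism
\[
 B\cong k[[\Lambda']][[Q]]
\]
under which the monomials $q^\lambda$ $(\lambda\in\Lambda')$ and $x^m$
$(m\in Q)$ are homogeneous of degrees $\lambda$ and $m$. Every graded
ideal of $B$ is generated by monomials $x^m$.
\end{lem}

\begin{proof}
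The degrees of the units that are homogeneous at level $n$ form a subgroup
of $\Lambda/p^n$. Every unit has a unit component, so these subgroups form
a surjective inverse system. Let $\Lambda'\subset\Lambda$ be its limit. A
unit of degree $p\lambda$ at level $n+1$ is the $p$-th power of a unit of
degree $\lambda$ at level $n$. Hence $\Lambda'$ is saturated, and we
choose a complement $\Lambda''$.

For $\lambda\in\Lambda'$, an element of $1+\m_B$ of degree $\lambda$ at
level $n$ is unique up to $(1+\m_B)^{p^n}$. These elements converge to a
homogeneous element $q^\lambda\in1+\m_B$. We obtain a homomorphism
$k[[\Lambda']]\to B$. It is a section of the map $B\to k[[\Lambda']]$
obtained by reducing $\rho$ modulo $\m_B$. The kernel $\p$ of the latter
map is graded.

We claim that every graded ideal $\mathfrak c$ is generated by homogeneous
elements with degrees in $\Lambda''$. Coarsen the gradings along the
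projection $\Lambda\to\Lambda''$. Elements of nonzero coarse degree are
not units, so $\m_B$ is graded for the coarse gradings. The
finite-dimensional space $\mathfrak c/\m_B\mathfrak c$ is thus graded by
$\Lambda''$. Take a class of degree $\mu\in\Lambda''$ and a representative
$f$. At level $n$, the class is also represented by
\[
 \sum_\lambda f_{\mu+\lambda}\,q^{-\lambda},
\]
where $\lambda\in\Lambda'$ runs through representatives of $\Lambda'/p^n$.
This element has degree $\mu$ at level $n$. The representatives with this
property form a decreasing sequence of nonempty closed affine subspaces of
the linearly compact space $B$. They have a common element, which proves
the claim.

Apply the claim to $\p$, and let $Q$ be the monoid generated by the
degrees of finitely many such generators. It has no nonzero units, since a
nonempty product of the generators is not a scalar. As $Q^{\mathrm{gp}}$
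is free, we can choose homogeneous elements $x^m$ of degree
$m\in Q^{\mathrm{gp}}$ with $x^mx^{m'}=x^{m+m'}$. We get a surjection
$k[[\Lambda']][[Q]]\to B$. If $f=\sum g_mx^m$ with $g_m\in k[[\Lambda']]$,
then $g_mx^m$ is the limit of the components of $f$ of coarse degree $m$.
So the surjection is injective, and every homogeneous element with degree
in $\Lambda''$ is a scalar multiple of some $x^m$ with $m\in Q$. Finally,
$Q$ is saturated because $B$ is normal.
\end{proof}

\begin{thm}\label{thm:resolution}
For all sufficiently large $\ell$, one of the following holds.
\begin{enumerate}[(a)]
\item The group $\Pi$ is finite, and $R_\ell=R_\infty\cong k[[\Lambda]]$
equivariantly.
\item There is a $\Pi/\Pi_\ell$-equivariant log resolution $(Y,E)$ of
$R_\ell$ such that $\Lambda$ extends to a lisse sheaf on $Y$ and
\[
 \dlog\colon\Lambda_1\otimes\sO_Y\longrightarrow\Omega^1_Y(\log E)
\]
is an isomorphism. Moreover, all nonempty intersections of components of
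$E$ are connected.
\end{enumerate}
\end{thm}

\begin{proof}
Let $B$ be as above. By Lemmas~\ref{lem:graded} and~\ref{lem:local}, the
ideal $\fb B$ is generated by a monomial $x^{m_0}$. This monomial vanishes
on every toric prime divisor $D$ of $\Spec B$. Otherwise the generic point
of $D$ would lie over $U_\ell$. Every $x^m$ would then be a unit times a
$p$-th power at that point, although some $x^m$ vanishes to order one
along $D$.

If $\fb=R_\ell$, it follows that $Q=0$, and so $R_\ell=B=k[[\Lambda]]$.
Lemma~\ref{lem:etale} gives $R_\infty=R_\ell$. We have
$\gamma q^\lambda=q^{\gamma\lambda}$ by uniqueness, and (a) holds.

Otherwise, the preimage in $Y_\ell$ of the closed point is formally the
toric boundary. By Artin approximation \cite{Pop}, we can approximate
$m\mapsto x^m$ by a monoid homomorphism from $Q$ to the henselian local
ring that sends $m_0$ to a generator of $\fb$. Thus $Y_\ell$, with this
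boundary, is log regular. Apply the functorial desingularization of log
regular schemes \cite[Section~3.4]{IT}, followed by two barycentric
subdivisions. This gives an equivariant log resolution $Y\to Y_\ell$ in
which the intersections of boundary components are connected.

The sheaf $\Lambda$ extends to $Y$ by Lemma~\ref{lem:etale}. Over
$\Spec B$, the scheme $Y$ is a toric modification. Hence
$\Omega^1_Y(\log E)$ has a basis consisting of $d$ forms of the shape
$\dlog q^\lambda$ and $\dlog x^m$. These forms belong to $\Lambda_1$,
which proves (b).
\end{proof}

\section{The exceptional divisor}\label{sec:cusp}

In this section we assume that Theorem~\ref{thm:resolution}(b) holds, and
we prove that $R$ is a cusp. Write $E=\sum E_i$. A \emph{stratum} is a
nonempty intersection $W=\bigcap_{i\in I}E_i$ with $I\ne\emptyset$. It is
a smooth projective variety, and the other components cut out a divisor
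$\partial W$ on it. We call $W$ \emph{minimal} if $\partial W=\emptyset$.

The monodromy of $\Lambda$ on $Y$ is trivial modulo $p^2$. Since the
congruence subgroup of level $p^2$ is torsion-free, we have the following.
\begin{equation}\label{eq:neat}
\parbox{0.85\textwidth}{In a torsion-free subquotient of $\Lambda|_W$ or
of its dual, a vector with finite monodromy orbit is fixed.}
\end{equation}

The order of $q^\lambda$ along $E_i$ defines a map
$\res_i\colon\Lambda|_{E_i}\to\Z_p$. The map
$\res_I\colon\Lambda|_W\to\Z_p^I$ is surjective, because modulo $p$ it is
given by the residues of logarithmic forms. Let $\Lambda_W$ be its kernel.

\'Etale locally on $Y$, we can thus represent a basis of $\Lambda_n$ by
local equations of the $E_i$ together with some units. These functions
form a $p$-basis. Consequently the gradings extend, \'etale locally, to
$\sO_Y$, to the sheaves $\sO_Y(\sum a_iE_i)$, and to the infinitesimal
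neighborhoods of the strata. In particular, the level one grading shows
that $W$ is $F$-split. The functions $q^\lambda$ with
$\lambda\in\Lambda_W$ restrict to $W$. They give an isomorphism
$\Lambda_W/p\otimes\sO_W\cong\Omega^1_W(\log\partial W)$, so this bundle
is trivial.

\subsection{Strata and their neighborhoods}

\begin{lem}\label{lem:strata}
Every stratum $W$ is a toric bundle over an ordinary abelian variety
$A_W$, with boundary $\partial W$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:awz}, there is a Galois \'etale cover $W'\to W$ that
is a toric bundle over an ordinary abelian variety $A'$. Let $H$ be its
group.

Suppose first that $W$ is minimal, so that $W'=A'$. The argument for
\eqref{eq:quotient} applies on $A'$ to the section of $C$ fixing
$\Lambda_W/p$. It shows that $\nu_n/(\Lambda_W/p^n)$ is an iterated
extension of copies of $B\Omega^1_{A'}$, which has no global sections.
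Therefore
\[
 H^0(A',\Lambda_W/p^n)=H^0(A',\nu_n)=\Pic(A')[p^n]
 \cong(\Z/p^n)^{\dim W}.
\]
So the monodromy of $\Lambda_W$ is the action of $H$ on the $p$-adic Tate
module of $\Pic(A')$. This action is trivial by \eqref{eq:neat}. The
$p$-power torsion points are dense in $\Pic^0(A')$, and hence $H$ acts by
translations. Thus $W$ is an ordinary abelian variety.

In general, let $D$ be a boundary component of $W'$, and let $u_D$ be the
primitive generator of its ray. Since $\pi_1(D)=\pi_1(W')$, the residue
along $D$ extends to a map $\res_D\colon\Lambda_W|_{W'}\to\Z_p$. On a
general fiber of $W'\to A'$, the divisor of $q^\lambda$ is congruent to
$\sum_D\res_D(\lambda)D$ modulo $p^n$. By the usual presentation of the
Picard group of a toric variety, there is a character $m$ such that
\[
 \res_D(\lambda)\equiv\langle u_D,m\rangle\pmod{p^n}
 \qquad\text{for all }D.
\]
Every class of $m$ modulo $p^n$ occurs, because the residues at a minimal
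stratum are jointly surjective. The functionals $\res_D$ are therefore
pairwise distinct. They are permuted by the monodromy on $W$, so
\eqref{eq:neat} shows that $H$ preserves every $D$.

It follows that $H$ commutes with the torus and preserves each minimal
stratum $Z'\cong A'$ of $W'$. Thus $H$ acts freely on $A'$, and $W$ is a
toric bundle over $A'/H\cong Z'/H$. The latter is a minimal stratum of
$Y$, and so it is an ordinary abelian variety by the first case.
\end{proof}

Let $\mathbf N_W$ be the total space of the normal bundle
$\bigoplus_{i\in I}\sO_Y(E_i)|_W$. Every line bundle on $W$ is the twist
of a pullback from $A_W$ by a boundary divisor. Hence $\mathbf N_W$ is a
toric bundle over $A_W$, whose boundary components correspond to the $E_i$
meeting $W$. Let $P_W\subset\mathbf N_W$ be the open torus torsor.

If $W'\subset W$ is a stratum, then $\mathbf N_{W'}$ is the normal bundle
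of $W'$ in $\mathbf N_W$. In a smooth toric bundle, the normal bundle of a
closed stratum is canonically the open subset defined by its star. We
obtain open immersions $\mathbf N_{W'}\subset\mathbf N_W$ and isomorphisms
$P_{W'}\cong P_W$, which are transitive for chains of strata.

\begin{lem}\label{lem:linear}
There is a canonical isomorphism $\iota_W$ between the completions of $Y$
and of $\mathbf N_W$ along $W$, which respects the boundaries. For
$W'\subset W$, it induces $\iota_{W'}$.
\end{lem}

\begin{proof}
Let $\mathcal I_W$ be the ideal of $W$. After coarsening by $\res_I$, the
level $n$ grading descends to a $(\Z/p^n)^I$-grading of
$\sO_Y/\mathcal I_W^j$. The summand $\sO_Y(-\sum_{i\in I}a_iE_i)|_W$ of
the associated graded ring has degree $(a_i)$. For $p^n>j$ these degrees
are distinct, so the grading splits the filtration multiplicatively. This
defines $\iota_W$. It respects the boundaries because the $E_i$ have
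homogeneous local equations.

It suffices to prove compatibility with a minimal stratum
$Z=\bigcap_{i\in I'}E_i\subset W$, since formal functions along any
stratum inject into those along a minimal stratum contained in it. We must
show that a torus eigenfunction of weight $m\in\mathbb N^{I'}$ on
$\mathbf N_W$ has degree $m$ for the grading defined by $\res_{I'}$.

The stratum $Z$ is a section of $\pi\colon W\to A_W$, and
$\pi_1(Z)=\pi_1(W)$. Hence $\res_{I'}$ extends to $W$. It defines gradings
on the neighborhoods of $W$ refining those used above, so $\iota_W$
respects them. Let $V\subset A_W$ be affine and open. The ring
$\sO(V)=H^0(\pi^{-1}V,\sO_W)$ lies in degree zero, as one sees by
restricting to $Z$. The eigenfunctions of weight $m$ over $V$ form the
graded module
\[
 H^0\bigl(\pi^{-1}V,\ \sO_Y(-\textstyle\sum a_iE_i)|_W\bigr),
\]
where the $a_i$ are the orders of the character $m$ along all the boundary
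components of $\mathbf N_W$. This is an invertible $\sO(V)$-module, so it
is concentrated in one degree. Restriction to $Z$ shows that the degree
is $m$.
\end{proof}

\subsection{The Newton polyhedron}

\begin{prop}\label{prop:cusp}
The ring $R$ is a cusp, with $R'=R_\ell$ and log resolution $Y$.
\end{prop}

\begin{proof}
The dual complex $\sD$ of $E$ is a connected simplicial complex. Its
universal cover $\widetilde\sD$ defines a Zariski covering
$\widetilde Y\to\widehat Y$ with group $\Gamma'=\pi_1(\sD)$. Each stratum
of $\widetilde Y$ maps isomorphically to a stratum of $Y$.

Since $\widetilde\sD$ is simply connected, the isomorphisms
$P_{W'}\cong P_W$ identify the torsors attached to all strata of
$\widetilde Y$ with a single torsor $P=\Spec_A\bigoplus_{m\in M}L_m$. Each
stratum $W$ of $\widetilde Y$ then determines a regular cone
$\sigma_W\subset N_\R$, namely the cone of the zero section of
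$\mathbf N_W$. If $W$ is a component, the cones $\sigma_{W'}$ with
$W'\subset W$ are distinct cones of the fan of $\mathbf N_W$. As $W$ is
proper, their relative interiors form an open neighborhood of the open ray
of $\sigma_W$.

Completing along a minimal stratum of $\widetilde Y$ gives an injective
expansion
\[
 R_\ell\longrightarrow\prod_{m\in M}H^0(A,L_m),\qquad
 f\longmapsto\sum f_m.
\]
It does not depend on the minimal stratum. Indeed, for two minimal strata
in the same component $W$, Lemma~\ref{lem:linear} shows that both
expansions are the weight decomposition of one formal function on
$\mathbf N_W$. The general case follows by connectedness.

Choose an effective exceptional divisor $D=\sum d_iE_i$ with $-D$ ample,
and set
\[
 S=\{m\in M\mid f_m\ne0\text{ for some }f\in H^0(Y,\sO_Y(-D))\}.
\]
This set is infinite, since $H^0(Y,\sO_Y(-D))$ is infinite-dimensional.
Let $Z$ be a minimal stratum of $\widetilde Y$. Let $(e_i)$ be the basis
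of $M$ dual to the rays of $\sigma_Z$, and put $m_Z=\sum d_ie_i$. There
are only finitely many strata in $Y$. After replacing $D$ by a multiple,
we may therefore assume for every $Z$ that $L_{m_Z}$ and the $L_{m_Z+e_i}$
have nonzero sections, and that all sections of
$\sO_Y(-D)\otimes\sO_Y/\mathcal I_Z^2$ lift to $Y$. Then $S$ contains
$m_Z$ and the $m_Z+e_i$, and it is contained in $m_Z+\sum\mathbb Ne_i$.
Consequently,
\begin{equation}\label{eq:normal}
 \sigma_Z=\{u\in N_\R\mid
 \langle u,m\rangle\ge\langle u,m_Z\rangle\text{ for all }m\in S\}.
\end{equation}

By \eqref{eq:normal}, any two of the cones $\sigma_Z$ meet in a common
face. Thus the cones $\sigma_W$, together with $0$, form a fan $\Sigma$.
Put $\sC=|\Sigma|\setminus\{0\}$. By the description of stars above, $\sC$
is open, and the simplicial map $\widetilde\sD\to\sC/\R_{>0}$ is an
isomorphism on the star of every vertex. Hence it is a covering map.

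Let $\sC'$ be the interior of the convex cone of all $u$ that are bounded
below on $S$. Then $\sC\subset\sC'$, and $0\notin\sC'$ because $S$ is
infinite. Near any point of $\sC'$ there is a uniform estimate
$\langle u,m\rangle\ge\varepsilon\|m\|-c$ for $m\in S$, with
$\varepsilon>0$. Only finitely many $m\in S$ can then minimize such a $u$.
By \eqref{eq:normal}, $\Sigma$ is locally finite on $\sC'$, and so $\sC$
is closed in $\sC'$. Therefore $\sC=\sC'$ is convex, and the covering
$\widetilde\sD\to\sC/\R_{>0}$ is an isomorphism. The closure of $\sC$
contains no line, since $S\subset\sC^\vee$ spans $M_\R$.

The strata of $\widetilde Y$ and of $\widehat P_\Sigma$ now correspond
bijectively. By Lemma~\ref{lem:linear}, the isomorphisms $\iota_W$ along
the components agree along their intersections. They glue to an
isomorphism $\widetilde Y\cong\widehat P_\Sigma$. Let $\Gamma$ be the
group of automorphisms of $\widetilde Y$ lying over elements of
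$\Pi/\Pi_\ell$. All our constructions are functorial in $(Y,\Lambda)$.
Hence $\Gamma$ acts through automorphisms of $P$ preserving $\Sigma$, as
required.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (1). By Lemmas~\ref{lem:criterion} and~\ref{lem:ordinary}, the
sequence \eqref{eq:cartier} has an ordinary section, and (2) follows with
$e=1$. Conversely, (2) implies that \eqref{eq:cartier} splits by
Lemma~\ref{lem:vanishing}, which gives (1). The implication
$(3)\Rightarrow(1)$ is Proposition~\ref{prop:converse}.

To prove $(1)\Rightarrow(3)$, take $\Lambda$ as in
Proposition~\ref{prop:lambda} and apply Theorem~\ref{thm:resolution}. In
case (b), $R$ is a cusp by Proposition~\ref{prop:cusp}. In case (a), we
have $R=k[[\Lambda]]^\Pi$. The group $\Pi$ acts freely on the punctured
spectrum, which is the eigenvalue condition. Its order is divisible by
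$p$, since otherwise $R$ would be a direct summand of a regular ring, and
hence strongly $F$-regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Strongly $F$-regular $\Q$-Gorenstein rings are klt \cite{HW}, so we may
assume that $R$ is not strongly $F$-regular. An element of order $p$
without the eigenvalue $1$ makes $\Q_p^d$ a vector space over
$\Q_p(\zeta_p)$, which forces $p-1\mid d$. We are therefore in the
situation of Section~\ref{sec:cusp}, and $R$ is a cusp.

Since $K_Y+E\sim0$, each $E_i$ has log discrepancy zero over $R_\ell$. By
Lemma~\ref{lem:linear}, the inertia group of $E_i$ in $\Pi/\Pi_\ell$ acts
faithfully on the normal bundle, so its order is prime to $p$. The induced
divisor over $R$ thus has log discrepancy zero, and $R$ is not klt. This
proves (1).

Let $d=3$. If $M$ has rank one, then $E=A$ and $R_\ell$ is a completed
cone over $A$. If $M$ has rank three, the cusp is toric. Suppose that $M$
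has rank two. Then $A$ is an elliptic curve, and $\Gamma'$ is generated by
an element $\gamma$ acting on $N$ with infinite order. The two boundary
rays of $\sC$ are eigenrays of $\gamma^2$, which has determinant one.
Hence $\gamma$ fixes no nonzero vector of $N$. But it fixes the linear
form $m\mapsto\deg L_m$, which is nonzero because $L_{m_Z}$ is ample. This
contradiction proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $U$ now be the smooth locus of $X$, and let $\xi=d\widetilde F/p$. The
divisor of the associated Frobenius splitting is an effective member of
$|(1-p)K_X|$, so it is zero. Thus $\xi$ is ordinary. Since $X\setminus U$
is finite and $d\ge3$, vector bundles on $U$ have finite-dimensional
$H^1$. The proofs of Lemma~\ref{lem:vanishing} and
Proposition~\ref{prop:lambda} therefore apply, and they give a sheaf
$\Lambda$ on $U$.

Apply Theorem~\ref{thm:resolution} to the restriction of $\Lambda$ to the
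completion at each singular point, with a common large $\ell$. Let $X'$ be
the normalization of $X$ in the minimal Galois cover trivializing
$\Lambda_\ell$. The local resolutions are blow-ups of ideals of finite
colength, so they define a projective resolution $(Y,E)$ of $X'$. The
bundle $\Omega^1_Y(\log E)\cong\Lambda_1\otimes\sO_Y$ is trivial, and the
level one grading shows that $Y$ is $F$-split. By Theorem~\ref{thm:awz},
an \'etale cover $Y'$ of $Y$ is a toric bundle over an ordinary abelian
variety. The generically finite map $Y'\to X$ contracts the boundary to a
finite set.

If the fibers had dimension at least two, all their invariant curves would
be contracted, and hence so would the fibers. If the fibers were
$\mathbb P^1$, the two boundary sections would have dual normal bundles,
and they could not both be contracted to points. Thus $Y'$ is an ordinary
abelian variety, $E=\emptyset$, and $Y'\to X$ is finite and \'etale over
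$U$. Its Galois closure is \'etale over $Y'$ by purity, so it is again an
ordinary abelian variety.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $n\ge4$ be a multiple of $p$, let $h$ be a general form of degree
$n/p$, and set
\[
 f=x_1x_2\cdots x_n-h^p.
\]
The ring $k[[x_1,\dots,x_n]]/(f)$ and the hypersurface
$X=V(f)\subset\mathbb P^{n-1}$ are $F$-liftable, by the computation used
for $xy-h^p$ in \cite{KT3}. Namely, the lifting $x_i\mapsto x_i^p$ sends
$x_1\cdots x_n-\widetilde h^p$ to $(x_1\cdots x_n)^p-(\widetilde h^p)^p$.
The singular locus is the union of the sets $V(x_i,x_j,h)$, so both are
normal. We have $K_X\sim0$, and the ring is not strongly $F$-regular
because its $a$-invariant is zero.

At a generic point of the singular locus, the equation has the form
$uv=h^p$ with $u,v,h$ regular parameters. Adjoining $u^{1/p}$ and
$h/u^{1/p}$ gives a regular purely inseparable cover. Hence every finite
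\'etale cover of the regular locus extends across these points. It then
extends everywhere, by purity for complete intersections
\cite[X.3.4]{SGA2}. So the regular loci of the ring and of $X$ are simply
connected. In particular, the ring is not a quasi-\'etale quotient of a
regular ring or of a cusp, and $X$ is not a quasi-\'etale quotient of an
abelian variety. For $p=2$ and $n=4$, the variety $X$ is a quartic surface
with twelve nodes.
\end{rem}

\end{document}
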